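# Asymptotic completeness for waves on dynamical spacetimes that settle down to Kerr or to Minkowski space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finite energy scattering theory for $\Box_g\phi=0$ on non-stationary, radiating spacetimes that converge to a Kerr black hole with any $|a|<M$. The map from Cauchy data to the radiation fields on the event horizon and on null infinity is an isomorphism of Hilbert spaces. We assume no symmetry, no field equation and no conformal compactification. The analogous theorem holds for spacetimes that converge to Minkowski space. It gives a scattering operator on the vacuum spacetimes produced by the nonlinear stability of Minkowski space.

## 1. Introduction

### 1.1. The problem and earlier results

Following Penrose and Friedlander [F], scattering can be viewed as a characteristic Cauchy problem with data on the boundary of spacetime. This formulation makes sense for time-dependent metrics. Hörmander [Hö] solved the characteristic problem in the energy space. Mason and Nicolas [MN] used his method to construct scattering operators for Dirac and Maxwell fields on non-stationary spacetimes with smooth conformal infinity. Nicolas [N1] lowered the regularity in Hörmander's theorem, with the stated aim of reaching generic non-stationary spacetimes such as those of Christodoulou and Klainerman [CK].

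The closest known results for the wave equation are the following.

* **Stationary black holes.** Asymptotic completeness holds on Schwarzschild [DK, N2] and on all subextremal Kerr spacetimes. The latter is a theorem of Dafermos, Rodnianski and Shlapentokh-Rothman [DRS2], whose proof uses separation of variables. Coudray [Co] treats a spherically symmetric Vaidya spacetime.
* **Dynamical black holes.** Perturbations of Kerr are now known to settle down to Kerr [KS, Hi2, Sz]. Ma and Szeftel [MS] and Hintz [Hi3] prove forward estimates for waves on such backgrounds. Their norms are non-degenerate at the horizon, and the blue-shift prevents a scattering theory in such norms [DRS2]. The backward construction of [DHR] needs exponentially decaying data.
* **Perturbations of Minkowski space.** There are precise asymptotics for the vacuum metric [Li], and local energy decay for classes of time-dependent metrics [MST].

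To my knowledge, finite energy asymptotic completeness was not known for general dynamical perturbations of any black hole, even Schwarzschild, nor for generic radiating vacuum perturbations of Minkowski space. We prove it in both settings.

### 1.2. Results

Fix $|a|<M$ and $0<\delta\le1$. Let $g_0$ be the Kerr metric in Boyer–Lindquist coordinates $(t,r,\omega)$, $\omega\in S^2$, and let $\nabla$ be the gradient on the unit sphere. Put $\Delta=r^2-2Mr+a^2$, with larger root $r_+$, and define $x$ by $dx/dr=(r^2+a^2)/\Delta$. Write
$$T=\partial_t,\qquad \Phi=\partial_\varphi,\qquad K=T+\Omega_H\Phi,\qquad \Omega_H=a/(r_+^2+a^2),$$
and let $\kappa>0$ be the surface gravity.

Fix a function $\tau\le t$ with $g_0$-timelike gradient such that $\tau-t$ depends only on $r$, $\tau=t$ for large $r$, and $\tau=t+x-(r-r_+)$ near $r_+$. Let $\mathcal M=\{\tau\ge0,\ r\ge r_+\}$, with the smooth structure of the future horizon $\mathcal H=\{r=r_+\}$. Let $\Sigma_\tau$ denote the level sets of $\tau$.

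For another metric $g$, put
$$H=\frac{d\mathrm{vol}_g}{d\mathrm{vol}_{g_0}}\,g^{-1}-g_0^{-1}.$$
For large $r$ we describe a covector by its components $\xi=(\xi_t,\xi_x,\xi^\flat)$ along $\partial_t,\partial_x,r^{-1}\nabla$, and we differentiate $H$ componentwise. Set
$$u=t-x,\qquad L=\partial_t+\partial_x,\qquad \lambda=\min(t,x,\langle u\rangle),\qquad \bar\xi=(\xi_t+\xi_x,\xi^\flat),$$
$$|\xi|_*^2=t^{-1-\delta}|\xi|^2+\langle u\rangle^{-1-\delta}|\bar\xi|^2 .$$
Let $\|\cdot\|_*$ be the pointwise norm of a bilinear form with respect to $|\cdot|_*$.

**Definition.** A smooth Lorentzian metric $g$ on $\mathcal M$ is *$\varepsilon$-admissible* if $d\tau$ is timelike, $\mathcal H$ is null, and the following hold.

* **(H1)** On every bounded range of $r$, $g-g_0$ and its derivatives of order at most 8 are $o(\tau^{-1-\delta})$.
* **(H2)** On bounded time intervals, $H\to0$ and $\partial_tH$ stays bounded as $r\to\infty$. For all sufficiently large $t$ and $x$,
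$$\|H\|_*+\lambda\|\partial_tH\|_*+\min(t,x)\|LH\|_*\le\varepsilon\lambda. \tag{1.1}$$

Inequality (1.1) holds for *every* $\varepsilon>0$ if, for some $\delta'>\delta$, the three forms $H$, $\lambda\partial_tH$ and $\min(t,x)LH$ are
$$\begin{aligned}&O(xt^{-1-\delta'})&&\text{for }x\le t/2,\\ &O(t^{-1/2-\delta'}),\ \text{with $(du,du)$ component }O(\langle u\rangle t^{-1-\delta'}),&&\text{for }x\ge t/2.\end{aligned}\tag{1.2}$$
So gravitational radiation of size $1/r$ may have any amplitude. The metric may also be far from Kerr for any finite time.

Let $\mathcal E$ be the completion of the smooth compactly supported Cauchy data on $\Sigma_0$ in the norm $\|\cdot\|_0$, where, in coordinates regular at $\mathcal H$,
$$\|\phi\|_\tau^2=\int_{\Sigma_\tau}\Big[(\partial_\tau\phi)^2+\Big(1-\frac{r_+}r\Big)(\partial_r\phi)^2+\frac{|\nabla\phi|^2+\phi^2}{r^2}\Big]r^2\,dr\,d\omega .$$
This is the degenerate energy of [DRS2]. Let $\mathbf n$ be the generator of $\mathcal H$ with $\mathbf n\tau=1$, let $\Theta$ be its expansion, and let $dA$ be the area form of the sections of $\mathcal H$.

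**Theorem 1.** *There is $\varepsilon>0$, depending only on the Kerr background and $\delta$, such that the following holds for every $\varepsilon$-admissible $g$. Let $\Box_g\phi=0$, with smooth compactly supported data. Then $(r\phi)(u+x,x,\omega)$ converges in $L^2_{\rm loc}(\mathbb R\times S^2)$ as $x\to\infty$. Put*
$$F_{\mathscr I}=\partial_u\lim_{x\to\infty} r\phi,\qquad F_{\mathcal H}=\big(\mathbf n\phi+\tfrac12\Theta\phi\big)\big|_{\mathcal H}.$$

1. *With constants independent of $\phi$ and of $\tau_1\ge0$,*
$$\|\phi\|_{\tau_1}^2\approx\int_{\mathcal H\cap\{\tau\ge\tau_1\}}F_{\mathcal H}^2\,d\tau\,dA+\int_{\mathbb R\times S^2}F_{\mathscr I}^2\,du\,d\omega .$$
2. *The map $\phi\mapsto(F_{\mathcal H},F_{\mathscr I})$ extends to an isomorphism*
$$\mathcal E\longrightarrow L^2(\mathcal H,d\tau\,dA)\oplus L^2(\mathbb R\times S^2).$$

Thus scattering states exist, are unique, and describe all finite energy solutions. Part 1 includes uniform boundedness of the degenerate energy, with no loss of derivatives.

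**Theorem 2.** *Let $g_0$ be the Minkowski metric on $[0,\infty)\times\mathbb R^3$, with $x=r$ and $\tau=t$. Let $g$ be a smooth Lorentzian metric with $dt$ timelike. Assume (H1) for derivatives of order at most 1, and (H2) with $\varepsilon=\varepsilon(\delta)$ small. Then the energies of a wave at all times are uniformly comparable, and $\phi\mapsto F_{\mathscr I}$ extends to an isomorphism $\dot H^1\times L^2\to L^2(\mathbb R\times S^2)$.*

**Corollary 3.** *Consider the global vacuum spacetimes of Lindblad and Rodnianski [LR], arising from smooth data $(1+M/r)\delta_{ij}+o(r^{-1-\gamma})$, $\gamma>0$, that are small in their norm of sufficiently high order. On these spacetimes the past and future radiation maps are isomorphisms. Hence the scattering operator $L^2(\mathscr I^-)\to L^2(\mathscr I^+)$ exists, is bounded, and has a bounded inverse.*

The fall-off assumed in [CK] corresponds to $\gamma=1/2$.

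**On the hypotheses.** If $g-g_0$ decays with all derivatives near $r=r_+$, there is a null hypersurface approaching $\{r=r_+\}$ at the same rate [Hi1, Theorem 3.2]; see also [ChK]. Placing the horizon at $r=r_+$ is then a choice of coordinates. The decay conditions are modelled on those in [MS] and [Hi2]. I verify them for the spacetimes of Corollary 3. I do not extract them from the Kerr stability papers, and Theorem 1 is a statement about the class defined above.

### 1.3. Inputs and method

We use two theorems about exact subextremal Kerr.

* **(K1)** [DRS1, Theorems 3.1 and 3.2] A wave with smooth compactly supported data is square integrable, with its first derivatives, over $\mathbb R_t\times\{|x|\le\rho\}$ for every $\rho$.
* **(K2)** [SR, Theorem 1.6] The separated radial equation has no nontrivial solution of real frequency $\sigma\ne0$ that is asymptotic to a multiple of $e^{i\sigma x}$ at $+\infty$ and to a multiple of $e^{-i(\sigma-\Omega_Hm)x}$ at $-\infty$.

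The main new device is the elliptic Fourier multiplier (4.2). It turns a positive energy into one that is conserved up to lower order terms, in both time directions. It exploits the separation of superradiance from trapping found in [DRS1]; compare also [DHRT]. We also use Alinhac's ghost weight [A], variants of the $r^p$ multipliers of [DR], a compactness argument in the spirit of [MST], and the Friedrichs commutator estimate, as in [N1].

## 2. A model equation

Let $\varpi_0=(r^2+a^2)^{1/2}$ and $\psi=\varpi_0\phi$. Up to a divergence, the Kerr Lagrangian is $\mathcal L_0\,dt\,dx\,d\omega$, where
$$\mathcal L_0=-(Z\psi)^2+\psi_x^2+w|\nabla\psi+a(T\psi)\Phi|^2+q\psi^2,$$
$$Z=T+a\varpi_0^{-2}\Phi,\qquad w=\Delta\varpi_0^{-4},\qquad q=\Delta\varpi_0^{-8}\big(a^2\Delta+2Mr(r^2-a^2)\big)>0 .$$
As $x\to+\infty$, $w\sim x^{-2}$ and $q\sim2Mx^{-3}$. As $x\to-\infty$, both are asymptotic to multiples of $e^{2\kappa x}$. These asymptotics can be differentiated. We identify quadratic forms with symmetric bilinear forms. Unmarked integrals are taken with $dt\,dx\,d\omega$.

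**The ends.** The field $Z$ is timelike everywhere, $K$ is timelike for $x\ll0$, and $T$ is timelike for $x\gg0$. So for large $R$ there is a timelike field
$$V=T+\Omega(x)\Phi,\qquad V=K\ \text{ for }x\le-R,\qquad V=T\ \text{ for }x\ge R.$$
We call these two regions the *horizon end* and the *far end*. Put
$$y=|x|,\quad u=t-y,\quad L=V+\partial_y,\quad\dot\psi=V\psi,\quad Y=w|\nabla\psi|^2+q\psi^2,\quad\tilde Y=Y+w\dot\psi^2 .$$
On each end we use angular coordinates that are constant along $V$. There
$$\mathcal L_0=-\dot\psi^2+\psi_y^2+\mathcal A,\qquad \mathcal A=w\,\mathsf b(\nabla\psi,\dot\psi)+q\psi^2 .$$
The quadratic form $\mathsf b$ is bounded and $\partial_y\mathsf b=O(w)$. Its $\nabla\psi\nabla\psi$ part is uniformly positive for large $y$; on the horizon end this uses $a\Omega_H<1$. Let $\mathcal A'$ be obtained by differentiating the coefficients of $\mathcal A$ in $y$. For $y\ge R$ and $0\le\mu\le1/y$ we get
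$$cY-Cw\dot\psi^2\le\mathcal A\le C\tilde Y,\qquad-\mathcal A'-\mu\mathcal A\ge r^{-1}(cY-Cw\dot\psi^2), \tag{2.1}$$
with $c,C$ independent of $R$ large. We fix $R$ large, in particular so that $Cw/r\le\frac12y^{-2}$ on the ends and $\tau=t$ on the far end.

**The perturbation.** Let
$$D^\flat\psi=w^{1/2}(\nabla\psi,\psi),\qquad D\psi=(\dot\psi,\psi_x,D^\flat\psi),\qquad \bar D\psi=(L\psi,D^\flat\psi).$$
Define the operator $P$ on $\mathbb R_t\times\mathbb R_x\times S^2$ by
$$\langle P\psi,v\rangle=\int\mathcal L_0(\psi,v)+h(D\psi,Dv),$$
and let $P_0$ be the case $h=0$. Here $h$ is a smooth symmetric form, supported in $t\ge1$, with the following properties.

* **(h1)** For $-R-1\le x\le2R$, $h$ and its first derivatives are bounded by $\varepsilon t^{-1-\delta}$.
* **(h2)** For $x\le-R-1$ and $\partial\in\{1,T,\Phi,\partial_x\}$,
$$|(\partial h)(\xi,\zeta)|\le\varepsilon\big(w^{1/2}|\xi||\zeta|+|\xi^\flat||\zeta^\flat|\big).$$
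* **(h3)** For $x\ge R$, $h$ satisfies (1.1).
* **(h4)** On bounded ranges of $x$, $h\to0$ in $C^1$ as $t\to\infty$.

In particular $|h|+|Vh|\lesssim\varepsilon$, so $P$ is hyperbolic with bounded speed in $x$. A *solution* will mean a smooth real solution of $P\psi=0$ with compact support on each slice $\{t=\text{const}\}$.

**Energy.** Let $E(t)=E[\psi](t)=\int|D\psi|^2dx\,d\omega$. For $\theta\in C_c^\infty(\mathbb R_t)$,
$$\int\mathcal L_0(\psi,\theta V\psi)=-\int\theta'E_0[\psi]\,dt+\int\theta\,\Omega'\psi_x\Phi\psi, \tag{2.2}$$
where $E_0$ is the Kerr energy associated with $V$. Since $V$ and $dt$ are timelike, (2.1) and Hardy's inequality give
$$E_0\approx\int(\dot\psi^2+\psi_x^2+Y)\,dx\,d\omega\approx E .$$
Testing $P\psi=0$ with $\theta V\psi$ and applying Gronwall's lemma gives
$$E(t)\le Ce^{C|t-s|}E(s). \tag{2.3}$$

**Spacetime norms.** Let $\hat\psi$ be the Fourier transform with respect to $e^{-i\sigma t+im\varphi}$, and let $\Lambda=(1+\sigma^2+m^2)^{1/2}$. Define
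$$e_*=\langle t\rangle^{-1-\delta}|D\psi|^2+1_{y\ge R+1}\big(y^{-2}|D\psi|^2+r^{-1}Y\big)+1_{t\ge1,\,y\ge R}\,\langle u\rangle^{-1-\delta}|\bar D\psi|^2,$$
$$S=\sup_{t\in\mathbb R}E(t),\qquad W^2=\int e_*,\qquad X^2=S+W^2,\qquad N=\|\Lambda^{-3}\hat\psi\|_{L^2(y\le14R)} .$$

**Proposition 4.** *For small $\varepsilon$, the following hold for all solutions and all $s\in\mathbb R$.*

* **(a)** *$X^2+N^2\lesssim E(s)$.*
* **(b)** *On each end, the translates $\dot\psi(t+n,y+n,\omega)$ converge in $L^2_{\rm loc}$, as $n\to\infty$, to a function $F_\pm(t-y,\omega)$. Moreover $E(s)\approx\|F_+\|_{L^2}^2+\|F_-\|_{L^2}^2$.*
* **(c)** *Let $G_\pm\in C_c^\infty(\mathbb R\times S^2)$. Consider the solution whose Cauchy data at $t=n$ are those of $G_\pm(u,\omega)$ on the two ends. As $n\to\infty$, its fields $F_\pm$ converge weakly to $\partial_uG_\pm$.*

*The constants depend only on the Kerr background and $\delta$.*

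Sections 3 and 4 prove (a). For this we may assume that $h$ has compact support in $t$. Indeed, multiplying $h$ by a cutoff in $t/n$ preserves (h1)–(h4) up to a constant factor and does not change $\psi$ for $t\le n$. The bound then passes to the limit $n\to\infty$ by weak lower semicontinuity.

Under this assumption, $\psi$ and all $T^j\Phi^k\psi$ are Kerr waves for large $|t|$. By (K1) they lie in $H^1(\mathbb R\times\{y\le\rho\})$ for every $\rho$, and by (2.2) their energies are bounded. The proof of (3.3) below shows that $W$ is finite too, because the terms containing $h$ are integrated over a compact set. So every quantity that we absorb is finite.

## 3. Estimates on the ends

Let $\alpha,\beta$ be functions of $(t,y)$, supported in one end and in a bounded time interval. Test $P\psi=0$ with $2(\alpha\dot\psi+\beta\psi_y)$ and integrate by parts. This gives
$$\int\mathcal B=O\Big(\int w^{1/2}\tilde Y^{1/2}|\alpha_t\dot\psi+\beta_t\psi_y|\Big)+\int\mathrm{Err}, \tag{3.1}$$
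where
$$\mathcal B=(\beta_y-\alpha_t)(\dot\psi^2+\psi_y^2)+2(\alpha_y-\beta_t)\dot\psi\psi_y-(\alpha_t+\beta_y)\mathcal A-\beta\mathcal A',$$
$$\begin{aligned}\mathrm{Err}={}&\big[(\alpha V+\beta\partial_y)h+(\alpha_t+\beta_y)h\big](D\psi,D\psi)\\&-2h\Big(D\psi,\ \dot\psi\,d\alpha+\psi_y\,d\beta-\beta\frac{w_y}{2w}(0,0,D^\flat\psi)\Big),\end{aligned}$$
and $d\alpha=(\alpha_t,\alpha_x,0)$.

Fix a cutoff $\chi(y)$ equal to $0$ for $y\le R+1$ and to $1$ for $y\ge R+2$. Unless stated otherwise, $\theta(t)$ rises from 0 to 1 on one unit interval and falls back to 0 on a later one. We mostly use two kinds of multiplier:

* **(A)** $(\alpha,\beta)=\theta\cdot(\alpha_0(y),\beta_0(y))$, with $\alpha_0,\beta_0=O(1)$ and $\alpha_0',\beta_0'=O(y^{-2})$;
* **(B)** $(\alpha,\beta)=(\theta\chi k(u),0)$, with $|k|+\langle u\rangle|k'|=O(1)$.

For both,
$$|\mathrm{Err}|\lesssim\varepsilon e_*+1_{x\ge R}\,|\theta'|\,|h|\,|D\psi|^2 . \tag{3.2}$$
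For $y\le R+1$ this follows from (h1). On the rest of the horizon end it follows from (h2), since $w^{1/2}\lesssim y^{-2}$, $|D^\flat\psi|^2\approx Y$, and $d\alpha,d\beta$ have no $\flat$ component. On the far end it follows from
$$\|Th\|_*+\|\partial_yh\|_*+(y^{-1}+\langle u\rangle^{-1})\|h\|_*\lesssim\varepsilon,\qquad|du|_*|D\psi|\lesssim|D\psi|_*,\qquad|dy|_*\lesssim1 .$$

**Lemma 5.** *For all $s$ and all $\rho\ge R+2$,*
$$W^2\le C(S+N^2+\varepsilon X^2), \tag{3.3}$$
$$\int_{\pm(t-s)\ge-1,\ R+2\le y\le\rho}(\psi_y\pm\dot\psi)^2\le CX^2+C_\rho\big(E(s)+\varepsilon X^2\big). \tag{3.4}$$
*The constant $C$ does not depend on $\rho$.*

*Proof.* The first term of $e_*$ has integral $O(S)$.

*The second term of $e_*$.* Let $f=(1-R/y)_+^{12}$. Choose $\ell_1$ with
$$f/y^2\le\ell_1\le\min(f',f/y),$$
equal to $f/y^2$ for $y\le13R$ and to $f'$ for $y\ge14R$. Put $\ell=f'-\ell_1$ and test the equation with $\theta(2f\psi_y+\ell\psi)$. The terms containing $\theta'$ or $h$ are $O(S+\varepsilon X^2)$. What remains is $\theta$ times
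$$\ell_1\dot\psi^2+(2f'-\ell_1)\psi_y^2-\ell_1\mathcal A-f\mathcal A'-\tfrac12\ell''\psi^2 .$$
The function $\ell''$ is supported in $y\le14R$ and is $O(f^{3/4})$. Letting $\theta\to1$ and using (2.1), we obtain
$$\int f\big[y^{-2}(\dot\psi^2+\psi_y^2)+r^{-1}Y\big]\lesssim S+\varepsilon X^2+\int_{y\le14R}f^{3/4}\psi^2 .$$
For every $\gamma>0$ we have $f^{3/4}\le\gamma f\Lambda^2+C_\gamma\Lambda^{-6}$. By Plancherel, the last integral is therefore absorbed at the cost of $CN^2$. Since $y^{-2}|D^\flat\psi|^2\lesssim r^{-1}Y$, this bounds the second term of $e_*$.

*The third term of $e_*$.* For $y\le R+2$ it is dominated by the first. Use (B) with $k(u)=\int_u^\infty\langle u'\rangle^{-1-\delta}du'$. The main term of $\mathcal B$ is $\theta\chi|k'|((L\psi)^2+\mathcal A)$. The terms with $\theta'$ are $O(S)$. The terms with $\chi'$, and all multiples of $w\dot\psi^2$, are controlled by the previous step. Cauchy–Schwarz absorbs the $O$-term of (3.1). This bounds the integral of $\langle u\rangle^{-1-\delta}((L\psi)^2+Y)$.

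Only $w\psi^2$ on the far end remains. Along a ray of $L$ that enters $\{t\ge1,\ x\ge R+2\}$ at $x=x_0$, Hardy's inequality gives
$$\int_{x_0}^\infty x^{-2}\psi^2dx\le2x_0^{-1}\psi(x_0)^2+4\int_{x_0}^\infty(L\psi)^2dx .$$
The integral over $S^2$ of the first term on the right is $O(S)$. Integrating against $\langle u\rangle^{-1-\delta}du\,d\omega$ completes the proof of (3.3).

*Proof of (3.4).* Take $\alpha=\beta=\theta p$, where $p=\chi y/(1+y/\rho)$ and $\theta$ rises on $[s-2,s-1]$. This is of type (A), with constants depending on $\rho$, so $\int|\mathrm{Err}|\le C_\rho\varepsilon X^2$. We have
$$\mathcal B=\theta\big[p'(L\psi)^2-p'\mathcal A-p\mathcal A'\big]-\theta'p\big[(L\psi)^2+\mathcal A\big].$$
For $y\ge R+2$ we have $0\le p'\le p/y\le1$. By (2.1), the first bracket is at least $\frac14 1_{R+2\le y\le\rho}(L\psi)^2-Ce_*$.

Where $\theta$ rises, the remaining terms contribute at most $C_\rho E(s)$, by (2.3). Where $\theta$ falls, they are, together with the $O$-term, at least $-C|\theta'|pw|D\psi|^2$. Since $pw\le C$ uniformly in $\rho$, this contributes $O(S)$.

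Sending the later cutoff to $+\infty$ proves (3.4) with the plus sign. For the minus sign, take $\alpha=-\beta$ and reverse time. ∎

## 4. The uniform energy bound

At frequency $(\sigma,m)$, the field $V$ becomes $-iz$, with $z=\sigma-\Omega(x)m$. The operators $L$ and $P_0$ become $\hat L=\partial_y-iz$ and
$$\hat P=-\partial_x^2-(\sigma-am\varpi_0^{-2})^2+w\,\mathcal C+q,\qquad\mathcal C=-\Delta_{S^2}-2a\sigma m+a^2\sigma^2|\Phi|^2 .$$
For $v(x,\omega)$ with $\Phi v=imv$, put $\|v\|_1^2=\|v_x\|^2+\|\nabla v\|^2+\Lambda^2\|v\|^2$. Let $\|\cdot\|_{-1,\rho}$ be the dual norm, tested on functions supported in $y<\rho$. By Plancherel, these norms correspond to the spacetime $H^1$ and $H^{-1}$ norms.

### 4.1. An almost conserved positive energy

Since $V$ is timelike, $\mathcal L_0+C\dot\psi^2\ge c|D\psi|^2$ for $y\le R+1$. Also $|\nabla v|\ge|m||v|$. Hence there is $c_0>0$ such that
$$\langle\hat Pv,v\rangle\ge c\|v\|_1^2\qquad\text{if }\operatorname{supp}v\subset\{y\le R+1,\ |z|\le2c_0|m|\}. \tag{4.1}$$
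Choose a smooth positive function $\Gamma$ with $\Gamma(p)=|p|$ for $|p|\ge c_0$. Define
$$b(x,\sigma,m)=\Big(\frac{\Gamma(\sigma/m)}{\Gamma(z/m)}\Big)^{1/2}\quad(m\ne0),\qquad b(x,\sigma,0)=1. \tag{4.2}$$
This function is positive, and it is even, smooth and homogeneous of degree 0 in $(\sigma,m)\ne0$. On $\mathbb R\times\mathbb Z$, both $b$ and $1/b$ agree with standard symbols of order 0. It is independent of $x$ on the horizon end and equals 1 on the far end. Its key property is
$$\partial_x(zb^2)=0\qquad\text{unless }y\le R,\ m\neq0\text{ and }|z|\le c_0|m|. \tag{4.3}$$
Indeed $zb^2=m\,\Gamma(\sigma/m)\operatorname{sgn}(z/m)$ when $|z|\ge c_0|m|>0$.

Let $B$ be the Fourier multiplier with symbol $b$. Let $J_\nu$ have symbol $j(\sigma/\nu,m/\nu)$, where $j\in C_c^\infty$ is real, even and equal to 1 near 0.

We use standard facts about operators in $(t,\varphi)$; see [T]. Operators of order 0 are bounded on $L^2$ with polynomial weights in $t$. If $Q$ has order 1, the Calderón–Coifman–Meyer estimate gives $\|[Q,f]\|_{L^2\to L^2}\lesssim\|f\|_{W^{1,\infty}}$.

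Fix $0\le\eta\in C_c^\infty(0,1)$ with integral 1. For $s'\ge s+1$, let $\theta$ be the cutoff with $\theta'=\eta(t-s)-\eta(t-s')$. We choose $\eta$ so that $\sqrt\theta$ is smooth. Put
$$\bar E[\psi](s)=\int\eta(t-s)E_0[\psi](t)\,dt,\qquad N_\infty=\sup_t\|\psi(t)\|_{L^2(y\le14R)} .$$
Weighted boundedness gives
$$\bar E[B^{\pm1}\psi](s)\lesssim\int\langle t-s\rangle^{-2}E[\psi](t)\,dt\lesssim\sup_{s'}\bar E[\psi](s'). \tag{4.4}$$
On $y\le14R$ we have $\|(1-J_\nu)\psi\|_{L^\infty_tL^2}\lesssim\nu^{-1}S^{1/2}$ and $\|J_\nu\psi\|_{H^1_tL^2}\lesssim\nu^4N$. So if $S$ and $N$ are finite, then for every $\gamma>0$,
$$N_\infty\le\gamma S^{1/2}+C_\gamma N,\qquad\lim_{t\to\infty}\|\psi(t)\|_{L^2(y\le14R)}=0. \tag{4.5}$$

**Lemma 6.** *Assume one of the following.*

1. *$A=B$, $h$ has compact support in $t$, and $\psi$ is a solution.*
2. *$A=B(1-J_\nu)$ with $\nu\ge1$, $\psi$ is smooth and supported in $y\le R+2$, $X$ and $N$ are finite, and $P\psi\in L^2$.*

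*Then, uniformly in $\nu$ and in $s'\ge s+1$,*
$$\begin{aligned}\big|\bar E[A\psi](s')-\bar E[A\psi](s)\big|\lesssim{}&|\langle AP\psi,\theta VA\psi\rangle|+\|P\psi\|_{H^{-1}(y<R+1)}^2\\&+N^2+S^{1/2}N_\infty+\varepsilon W^2+S\sup_{\operatorname{supp}\psi}|h| .\end{aligned}$$

*Proof.* Pair $P\psi$ with $Q\psi$, where $Q=A\theta VA$. In case 1 this is justified because all $T^j\Phi^k\psi$ have bounded energy. In case 2, replace $A$ by $AJ_{\nu'}$ and let $\nu'\to\infty$ at the end. The symbol of $A$, which we again call $b$, still satisfies (4.3). Primes on $A$ and $Q$ denote $x$-derivatives.

*The Kerr part.* We have $AP_0=P_0A+2A'\partial_x+A''$. By (2.2),
$$\int\mathcal L_0(\psi,Q\psi)=\bar E[A\psi](s')-\bar E[A\psi](s)+I,$$
$$I=\langle\theta\,\Omega'(A\psi)_x,\Phi A\psi\rangle+\langle\theta(2A'\psi_x+A''\psi),VA\psi\rangle .$$
The integrand of $I$ is supported in $y\le R$. Each term pairs $\psi_x$ or $\psi$ with $A_0\theta A_1\psi$, where $A_j$ is a multiplier of order $j$. The difference
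$$A_0\theta A_1-\sqrt\theta A_0A_1\sqrt\theta$$
has order 0, and its symbol decays rapidly away from $t=s$ and $t=s'$. So, up to an error $O(S^{1/2}N_\infty)$, we may delete $\theta$ in $I$ and replace $\psi$ by $\sqrt\theta\psi$.

Let $v$ be the Fourier transform of $\sqrt\theta\psi$. After Plancherel, the terms without $v_x$ are purely imaginary and drop out. The others add up to
$$\operatorname{Re}\sum_m\int-i\,\partial_x(zb^2)\,v\,\overline{v_x}\ d\sigma\,dx\,d\omega. \tag{4.6}$$

Choose cutoffs $\chi_1,\dots,\chi_4$ in $x$, with uniformly bounded derivatives, supported in the set in (4.1). We require $\chi_1=1$ on the exceptional set in (4.3), and $\chi_{j+1}=1$ on $\operatorname{supp}\chi_j$. The identity
$$\langle\hat P\chi_jv,\chi_jv\rangle=\operatorname{Re}\langle\hat Pv,\chi_j^2v\rangle+\|\chi_j'v\|^2$$
and (4.1) give $\|\chi_jv\|_1\lesssim\|\hat Pv\|_{-1,R+1}+\|\chi_j'v\|$. For $j\le3$ we also have $\|\chi_j'v\|\lesssim\Lambda^{-1}\|\chi_{j+1}v\|_1$. Hence
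$$\|\chi_1v\|_1\lesssim\|\hat Pv\|_{-1,R+1}+\Lambda^{-3}\|v\|_{L^2(y\le R+1)} .$$
Since $|\partial_x(zb^2)|\lesssim\Lambda$, the expression (4.6) is $O(\|P_0\sqrt\theta\psi\|^2_{H^{-1}(y<R+1)}+N^2)$. By (h1),
$$\|P_0\sqrt\theta\psi\|_{H^{-1}(y<R+1)}\lesssim\|P\psi\|_{H^{-1}(y<R+1)}+\varepsilon W+N_\infty .$$
This bounds $I$ as required.

*The perturbation.* We have $Q^*=-Q-A\theta'A$ and $DQ\psi=QD\psi+(A\theta'VA\psi,\,Q'\psi,\,0)$. The terms containing $\theta'$ contribute $O(S\sup_{\operatorname{supp}\psi}|h|)$. The term containing $Q'$ is supported in $y\le R$, and it is $O(\varepsilon W^2)$ by (h1). What remains is $\frac12\langle[h,Q]D\psi,D\psi\rangle$. We estimate it entry by entry, in the standard frame on $S^2$, at fixed $x$ and fixed polar angle.

* For $x\le-R-1$, the commutator estimate and (h2) give the bound $C\varepsilon\int(w^{1/2}|D\psi|^2+|D^\flat\psi|^2)\lesssim\varepsilon W^2$.
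* For $-R-1\le x\le2R$, put $\varsigma=\langle t\rangle^{-(1+\delta)/2}$ and $\tilde h=\varsigma^{-2}h$. Then
$$\varsigma^{-1}[h,Q]\varsigma^{-1}=\tilde h\,(\varsigma Q\varsigma^{-1})-(\varsigma^{-1}Q\varsigma)\,\tilde h .$$
Both conjugates differ from $Q$ by operators of order 0. By (h1) this operator has norm $O(\varepsilon)$, which gives $O(\varepsilon W^2)$.
* The region $x\ge2R$ occurs only in case 1. There $[h,Q]=-\theta\,Th$, and (h3) gives $O(\varepsilon W^2)$. ∎

Apply case 1. By (2.3) and (4.4), $S\lesssim\sup\bar E[B\psi]$, and $\bar E[B\psi](s')\le\gamma S+C_\gamma E(s)$ whenever $|s'-s|\le1$. With Lemma 6 and (4.5), this yields
$$S\le C\big(E(s)+N^2+\varepsilon X^2\big). \tag{4.7}$$

### 4.2. The lower order norm

**Lemma 7.** *For every $\gamma>0$ there is $\rho$ such that, for all $(\sigma,m)$ and all $v\in H^1_{\rm loc}$ with $\Phi v=imv$,*
$$\Lambda^{-3}\|v\|_{L^2(y\le14R)}\le\gamma\|v\|_{L^2(14R\le y\le15R)}+\gamma\|\hat Lv\|_{L^2(R+2\le y\le\rho)}+\rho\|\hat Pv\|_{-1,\rho}.$$

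*Proof.* Put $\Lambda_0=|(\sigma,am)|$.

*Large $\Lambda_0$.* Let $U=p^2/\Delta$, where $p=(r^2+a^2)\sigma-am$. Every critical point of $U$ in $r>r_+$ is a nondegenerate minimum. To see this, suppose first that $p=0$ there. Then $\sigma\ne0$ and $U_{rr}=8r^2\sigma^2/\Delta>0$. Otherwise $2p_r/p=\Delta_r/\Delta$ and $p_{rr}=p_r/r$, so
$$(\log U)_{rr}=\frac2\Delta\Big(\frac{(r-M)^2}\Delta-\frac Mr\Big)>0 .$$

On $y\le16R$, use the variable $l$ with $dl=w^{1/2}dx$, and put $\tilde v=w^{1/4}v$. Then
$$w^{-3/4}\hat Pv=\tilde P\tilde v:=-\tilde v_{ll}+(\mathcal C-U+q_1)\tilde v,$$
where $q_1$ is smooth and independent of the frequency. Let $l_0$ be the point where $U$ is smallest on this interval. By homogeneity and compactness, $U_{ll}\ge c\Lambda_0^2$ wherever $|U_l|\le c\Lambda_0^2$. It follows that $(l-l_0)U_l\ge c'\Lambda_0^2(l-l_0)^2$. For compactly supported $\tilde v$,
$$2\operatorname{Re}\big\langle\tilde P\tilde v,(l-l_0)\tilde v_l+\tfrac12\tilde v\big\rangle=2\|\tilde v_l\|^2+\int(l-l_0)(U-q_1)_l\,|\tilde v|^2\,dl\,d\omega .$$
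By the uncertainty principle, the right side is at least $\|\tilde v_l\|^2+(c\Lambda_0-C)\|\tilde v\|^2$. Thus for large $\Lambda_0$,
$$\|v\|\lesssim\|\hat Pv\|\qquad\text{if }\operatorname{supp}v\subset\{y<16R\}. \tag{4.8}$$

Now let $v$ be supported in $y\le15R$. For a large constant $C$, solve $(\hat P+C\Lambda^2)v_1=\hat Pv$ on $y<16R$ with Dirichlet conditions. Then $\|v_1\|_1\lesssim\|\hat Pv\|_{-1,16R}$. Apply (4.8) to $v-\tilde\chi v_1$, where $\tilde\chi$ is supported in $y<16R$ and equals 1 near $y\le15R$. This gives $\|v\|\lesssim\Lambda^2\|\hat Pv\|_{-1,16R}$. Cutting off a general $v$, we get
$$\|v\|_{L^2(y\le14R)}\lesssim\Lambda^2\big(\|\hat Pv\|_{-1,16R}+\|v\|_{L^2(14R\le y\le15R)}\big).$$
This proves the lemma when $\Lambda_0$ exceeds a constant depending on $\gamma$.

*Bounded $\Lambda_0$.* Suppose that the inequality fails for $\rho=n\to\infty$, with functions $v_n$ normalised in $L^2(y\le14R)$. Then $\hat Lv_n$ is bounded in $L^2(R+2\le y\le n)$, and $\hat Pv_n\to0$ in $H^{-1}_{\rm loc}$. Integrating $\hat Lv_n$ in $y$ bounds $v_n$ in $L^2_{\rm loc}$, and ellipticity then bounds it in $H^1_{\rm loc}$. In particular $m_n$ is bounded. Along a subsequence the frequencies converge, and $v_n$ converges in $L^2_{\rm loc}$ to some $v\ne0$ with
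$$\hat Pv=0,\qquad\hat Lv\in L^2(y\ge R+2).$$

Project onto an eigenfunction of $\mathcal C$ to obtain a nonzero solution of the radial equation, again called $v$. Its potential tends to $-z^2$ on each end, with integrable remainder. On an end where $z\ne0$, the solutions behave like $e^{\pm izy}$, and $\hat Lv\in L^2$ selects $e^{izy}$. If $z=0$ on the horizon end, the solutions behave like $1$ and $y$, and the condition selects $1$. So (K2) excludes $\sigma\ne0$.

If $\sigma=0$, the solutions on the far end behave like $r^{k+1}$ and $r^{-k}$ for an integer $k\ge0$. The condition selects $r^{-k}$, so $\bar vv_x\to0$ there.

* If $am\ne0$, the constancy of $\operatorname{Im}(\bar vv_x)$ forces the amplitude on the horizon end to vanish, so $v=0$.
* If $am=0$, the potential is positive and $\bar vv_x\to0$ on both ends. Integration by parts gives $v=0$.

In each case we have a contradiction. ∎

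**Proof of Proposition 4(a).** Use a cutoff in $t$ to write $\psi=\psi_++\psi_-$, with $\psi_\pm$ supported in $\pm(t-s)\ge-1$. By (2.3),
$$\|P_0\psi_\pm\|_{H^{-1}(y<\rho)}\le C_\rho\big(E(s)^{1/2}+\varepsilon W\big).$$
Apply Lemma 7 to $\hat\psi_+$, and its image under $(t,\varphi)\mapsto(-t,-\varphi)$ to $\hat\psi_-$. Plancherel and (3.4) give
$$N^2\le C\gamma^2X^2+C_\gamma\big(E(s)+\varepsilon X^2\big).$$
By (3.3) and (4.7), $X^2\le C(E(s)+N^2+\varepsilon X^2)$. Choose first $\gamma$ and then $\varepsilon$ small. ∎

## 5. All the energy is radiated

We return to general $h$ and fix a solution $\psi$. By (a), $X$ and $N$ are finite. Energy could fail to appear in the radiation fields in three ways. It could stay in a bounded region, drift to $u=\pm\infty$, or move to infinite frequency. We exclude these in turn.

### 5.1. No energy stays in a bounded region

We claim that
$$\lim_{s'\to\infty}\int_{y\le R+2}\eta(t-s')|D\psi|^2=0. \tag{5.1}$$
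On the shell $R+1\le y\le R+2$ this follows from $W<\infty$. Let $\chi_0$ be a step function rising on $[0,1]$, and put $\psi^n=(1-\chi)\chi_0(t-n)\psi$. Apply case 2 of Lemma 6 to $\psi^n$, with $s=0$.

The function $P\psi^n$ is a sum of two $L^2$ functions. One is supported in the shell, where $V\psi^n\in L^2$. The other has compact support in $t$. Hence, as $\nu\to\infty$, the first term on the right in Lemma 6 tends to 0 uniformly in $s'$. So does $\bar E[A\psi^n](0)$.

The other terms do not depend on $\nu$, and they tend to 0 as $n\to\infty$:

* $S[\psi^n]$ is bounded, $W[\psi^n]\to0$, and $\sup_{\operatorname{supp}\psi^n}|h|\to0$ by (h4).
* $N[\psi^n]\to0$, because multiplication by $\chi_0(t-n)$ tends strongly to 0 on $H^{-3}$.
* $N_\infty[\psi^n]$ and $\|P\psi^n\|_{H^{-1}(y<R+1)}$ are bounded by $C\sup_{t\ge n}\|\psi(t)\|_{L^2(y\le14R)}$, which tends to 0 by (4.5).

Given $\gamma>0$, we can therefore choose $n$ and then $\nu$ so that $\bar E[A\psi^n](s')\le\gamma$ for all $s'\ge1$. By (4.4),
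$$\limsup_{s'\to\infty}\bar E[(1-J_\nu)\psi^n](s')\le C\gamma .$$
On the other hand, $J_\nu\psi^n\in L^2$ and $P_0\psi^n\in H^{-1}$. Ellipticity at bounded frequencies gives $DJ_\nu\psi^n\in L^2$, so $\bar E[J_\nu\psi^n](s')\to0$. This proves (5.1).

### 5.2. No energy drifts to $u=\pm\infty$

On either end, consider the hypersurface $u=-u_1\exp(-t^{-\delta}/\delta)$, $t\ge1$. Its conormal is $du+\mu\,dt$, where $\mu=|u|t^{-1-\delta}$. On this covector the principal part of the Lagrangian equals
$$-2\mu-\mu^2+O\big(y^{-2}(1+\mu)^2\big)+O\big(\varepsilon(\mu+\mu^2)\big).$$
This is negative for large $u_1$, so the hypersurface is spacelike. By finite speed of propagation there is $u_0$ such that $\hat u:=u+u_0\ge1$ on $\operatorname{supp}\psi\cap\{t\ge1\}$. On this set $y\lesssim t$ and $\langle u\rangle\lesssim\hat u$. Constants in this subsection may depend on $u_0$.

**Lemma 8.** $\displaystyle\int_{t\ge2,\ y\ge R+2}\hat u^{-1}\big((L\psi)^2+Y\big)<\infty .$

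*Proof.* Use (3.1) with $\alpha=\beta=\theta\chi y/\hat u$. Here $\theta$ rises on $[1,2]$ and falls on $[n,2n]$, with $|\theta'|\lesssim1/t$. The regions $t\le2$ and $y\le R+2$ contribute $O(1)$, uniformly in $n$. Elsewhere,
$$\beta_y=\theta(\hat u^{-1}+y\hat u^{-2}),\qquad-Cy\le\beta_t\le0,\qquad L\beta=\beta/y+\theta'y/\hat u=O(\hat u^{-1}).$$
By (2.1),
$$\mathcal B\ge(\beta_y+|\beta_t|)(L\psi)^2+c\beta r^{-1}Y-Ce_* .$$
The integrand of the $O$-term is at most $\frac14|\beta_t|(L\psi)^2+Cyw\tilde Y$, and $yw\tilde Y\lesssim e_*$.

On the horizon end, (h2) gives $|\mathrm{Err}|\le C_1\varepsilon\beta Y+Ce_*$, with $C_1$ independent of $u_0$. The first term is absorbed.

On the far end, (h3) gives $\|Lh\|_*\lesssim\langle u\rangle/y$ and $\|h\|_*\lesssim\langle u\rangle$. Thus
$$\beta\|Lh\|_*+(|L\beta|+\beta/y)\|h\|_*\lesssim1 .$$
The only term of $\mathrm{Err}$ not covered by this bound is $2h(D\psi,d\beta)L\psi$. Since $d\beta=-\theta y\hat u^{-2}du+O(\hat u^{-1})$, it is bounded by
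$$C|D\psi|_*\big(\theta y\hat u^{-1}t^{-1/2}|L\psi|+|D\psi|_*\big)\le\tfrac14\beta_y(L\psi)^2+Ce_* .$$
Now let $n\to\infty$. ∎

Next use (B) with $k(u)=\chi_0(u/n-1)$, with $\theta=1$ on $[1,s']$ and $\theta'=-\eta(t-s')$ afterwards. Then
$$\mathcal B=\eta(t-s')\chi k\,(\dot\psi^2+\psi_y^2+\mathcal A)-\theta\chi k'\big((L\psi)^2+\mathcal A\big)+2\theta\chi'k\,\dot\psi\psi_y .$$
We have $|k'|\lesssim\hat u^{-1}$, and $|h|\lesssim n^{-\delta}$ on the part of the far end where $u\ge n$. So (3.1) and (3.2) give
$$\begin{aligned}\sup_{s'}\int_{y\ge R+2,\ u\ge2n}&\eta(t-s')(\dot\psi^2+\psi_y^2+Y)\\&\lesssim n^{-\delta}S+\int_{y\ge R+1,\ u\ge n}\Big[e_*+\frac{(L\psi)^2+Y}{\hat u}\Big].\end{aligned} \tag{5.2}$$
By Lemma 8, the right side tends to 0 as $n\to\infty$.

### 5.3. Weak limits, and proof of (c)

Work on one end, in a strip where $u$ is bounded and $y$ is large. Define a norm $|\cdot|_\circ$ by $|D\psi|_\circ^2=y^{-1-\delta}|D\psi|^2+|\bar D\psi|^2$. Then $\int|D\psi|_\circ^2\lesssim W^2$ over the strip. Regard $\mathcal A$ as a form in $D\psi$. The form $\mathsf k=\mathcal A+h$ satisfies
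$$|\mathsf k(\xi,\zeta)|+|(V\mathsf k)(\xi,\zeta)|\lesssim|\xi|_\circ|\zeta|_\circ . \tag{5.3}$$

For a test function $G(u,\omega)$, let
$$I_G(t)=\int\big[\dot\psi-\psi_y-\mathsf k(D\psi,dt)\big]G\,dy\,d\omega .$$
Testing the equation with $\theta(t)G$ gives $I_G'=-\int\mathsf k(D\psi,DG)\,dy\,d\omega$. Since $|DG|_\circ^2\lesssim y^{-1-\delta}$, the limit $I_G(\infty)$ exists, and
$$|I_G(t)-I_G(\infty)|\le C_GWt^{-\delta/2}, \tag{5.4}$$
with $C_G$ independent of $\psi$.

The bracket in $I_G$ equals $2\dot\psi+O(|D\psi|_\circ)$. The translates of $\dot\psi$ along $L$ are bounded in $L^2_{\rm loc}$. So they converge weakly to a function $F(u,\omega)$, with $I_G(\infty)=2\langle F,G\rangle$ and $\|F\|_{L^2}^2\lesssim S$.

For the solutions in (c), the energies at time $n$ are bounded. So are $S$ and $W$, by (a). Their data give $I_G(n)\to2\langle\partial_uG_\pm,G\rangle$. Hence (5.4) proves (c).

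### 5.4. Strong limits, and proof of (b)

Use coordinates $(u,y,\omega)$, so that $\partial_u=V$ and $L$ is the derivative in $y$ at fixed $u$. The equation becomes
$$2\int\dot\psi\,Lv=\int\tilde{\mathsf k}(D\psi,Dv),\qquad\tilde{\mathsf k}(D\psi,Dv)=\mathsf k(D\psi,Dv)+L\psi\,Lv,$$
and $\tilde{\mathsf k}$ also satisfies (5.3).

Let $0\le k\in C_c^\infty(\mathbb R_u)$. Let $J$ be an even, compactly supported mollifier in $u$, and let $\Pi$ be the projection onto spherical harmonics of degree at most $l$. Put $A=J\Pi$ and
$$M_A(y_1)=\int\eta(y-y_1)\,k\,(A\dot\psi)^2 .$$
Take $v=\theta(y)AkA\dot\psi$, where $\theta'=\eta(y-y_1)-\eta(y-y_2)$. The left side of the equation is then $M_A(y_1)-M_A(y_2)$. With $Q=Jk\partial_uJ$,
$$Dv=\theta\,QD\Pi\psi+\theta\,(Ak'A\dot\psi)\,du+\theta'(AkA\dot\psi)\,dy .$$

Let $W_1^2$ be the integral of $|D\psi|_\circ^2$ over the part $y\ge y_1$ of a fixed, slightly larger strip. The last two terms of $Dv$ contribute $O(W_1^2+W_1S^{1/2})$.

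In the first term, replace $\Pi$ by 1. For fixed $J$, the error tends to 0 as $l\to\infty$, uniformly in $y_2$. Since $Q+Q^*=-Jk'J$, the resulting contribution is
$$\tfrac12\big\langle\theta\big([\tilde{\mathsf k},Q]-Jk'J\tilde{\mathsf k}\big)D\psi,D\psi\big\rangle .$$
This is $O(W_1^2)$ uniformly in $J$, by (5.3) and the Friedrichs commutator estimate. Here we work entry by entry in the components $(\dot\psi,\bar D\psi)$, whose weights depend only on $y$.

For fixed $J$ and $\Pi$, the translates of $A\dot\psi$ are bounded in $H^1_{\rm loc}$, because $LA\dot\psi=\partial_uAL\psi$. Hence $M_A(y_2)\to\int k(AF)^2du\,d\omega$. Let $y_2\to\infty$, then $l\to\infty$, then $J\to1$. We obtain
$$\Big|M_1(y_1)-\int kF^2du\,d\omega\Big|\lesssim W_1^2+W_1S^{1/2}\longrightarrow0\qquad(y_1\to\infty).$$
Weak convergence and convergence of norms give strong convergence of the translates of $\dot\psi$.

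The translates of $L\psi$ and $Y^{1/2}$ tend to 0 in $L^2_{\rm loc}$, since $W<\infty$. Together with (5.1) and (5.2), this gives
$$\lim_{s'\to\infty}\int\eta(t-s')(\dot\psi^2+\psi_x^2+Y)=2\|F_+\|^2+2\|F_-\|^2 .$$
By (a), the energies at all times are comparable. This proves (b). ∎

We record one consequence. Since $\psi$ vanishes for $u\le-u_0$, and $L\psi$ is square integrable on strips,
$$\psi(u+y,y,\omega)\longrightarrow\int_{-\infty}^uF(u',\omega)\,du'\quad\text{in }L^2_{\rm loc}(\mathbb R\times S^2)\text{ as }y\to\infty. \tag{5.5}$$

## 6. Proof of Theorem 1

In this section $\varrho=r-r_+$. By continuity and (H1), $\mathcal H$ is a future boundary of $\mathcal M$, so the forward Cauchy problem is well posed.

### 6.1. Finite times

We need a version of Hörmander's theorem for the degenerate energy. Let $\mathcal E_\tau$ be the energy space on $\Sigma_\tau$. A logarithmic cutoff in $\varrho$ shows that data vanishing near $\mathcal H$ are dense in it.

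**Lemma 9.** *For $\tau_0<\tau_1$, the map sending $\phi$ to its data on $\Sigma_{\tau_1}$ and to $F_{\mathcal H}$ extends to an isomorphism*
$$\mathcal E_{\tau_0}\to\mathcal E_{\tau_1}\oplus L^2(\mathcal H\cap\{\tau_0\le\tau\le\tau_1\}).$$
*Its bounds are uniform for bounded $\tau_1$.*

*Proof.* Choose a smooth $\varpi>0$, equal to 1 for large $r$, with $\mathbf n\varpi=\frac12\Theta\varpi$ on $\mathcal H$. Then $\psi=\varpi\phi$ solves the wave equation of $\hat g=\varpi^{-2}g$ with a smooth potential, and $\mathcal H$ has zero expansion for $\hat g$.

Choose a vector field $\mathbf V$ that equals $\mathbf n$ on $\mathcal H$, is timelike elsewhere, has $g(\mathbf V,\mathbf V)\approx-\varrho$ near $\mathcal H$, and equals $T$ for large $r$. Add $r^{-2}\psi^2\mathbf V$ to its energy current. The flux through $\Sigma_\tau$ is then comparable to $\|\phi\|_\tau^2$. The flux through $\mathcal H$ is
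$$(\mathbf n\psi)^2d\tau\,d\hat A=F_{\mathcal H}^2\,d\tau\,dA .$$

The principal bulk term is a constant multiple of $\pi(d\psi,d\psi)$, where $\pi$ is the Lie derivative of $\hat g^{-1}\otimes d\mathrm{vol}_{\hat g}$ along $\mathbf V$. The normal part of this tensor density on $\mathcal H$ is $\mathbf n\otimes d\tau\,d\hat A$. It is invariant under $\mathbf n$ because the expansion vanishes. Hence $\pi(d\varrho,\cdot)=O(\varrho)$, and the bulk term is bounded by the degenerate energy density. Gronwall's lemma, in both directions, gives
$$\|\phi\|_{\tau_0}^2\approx\|\phi\|_{\tau_1}^2+\|F_{\mathcal H}\|^2_{L^2(\tau_0\le\tau\le\tau_1)} .$$

It remains to show that the range is dense. Prescribe smooth compactly supported data on $\Sigma_{\tau_1}$ vanishing near $\mathcal H$, and a smooth $F_{\mathcal H}$ vanishing near $\tau_1$. The definition of $F_{\mathcal H}$ and the wave equation give successive transport equations along $\mathbf n$ for all the traces $\partial_\varrho^j\phi|_{\mathcal H}$. Solve them with zero values at $\tau_1$. Borel's lemma gives a smooth $\phi_0$ with all the prescribed data, such that $\Box_g\phi_0$ vanishes to infinite order on $\mathcal H$.

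Extend $g$ slightly across $\mathcal H$, and extend $\Box_g\phi_0$ by zero. Remove this error by solving backwards from $\Sigma_{\tau_1}$ with zero data. By causality, the correction vanishes on $\mathcal H$. ∎

### 6.2. Reduction to the model equation

Near $\mathcal H$, use coordinates $(\tau,\varrho,\omega)$ in which $K=\partial_\tau$. Since $\mathcal H$ is null,
$$\frac{\operatorname{grad}\varrho}{g^{-1}(d\varrho,d\tau)}=\partial_\tau+\mathbf b+\mathbf c\,\varrho\,\partial_\varrho,$$
with $\mathbf b$ tangent to the spheres. By (H1), on $\mathcal H$ both $\mathbf b$ and $\mathbf c-2\kappa$ are $o(\tau^{-1-\delta})$ in $C^7$.

Let $\omega'$ be the limit at $\tau=\infty$ of the generator through $(\tau,\omega)$. Let $f$ solve $2\mathbf nf=2\kappa-\mathbf c$ on $\mathcal H$, with $f\to0$ at infinity, and put $\varrho'=e^f\varrho$. Both $\omega'-\omega$ and $f$ are $o(\tau^{-\delta})$ in $C^7$. Cut this change of coordinates off inside $x\le-R-2$, keeping $\tau$ fixed. For large $\tau$ it is a diffeomorphism, and it changes $\|\cdot\|_\tau$ by a uniformly bounded factor.

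Drop the primes, and define $t$ and $x$ by the Kerr formulas. On $\mathcal H$ we now have $\mathbf n=K$ and $\mathbf c=2\kappa$.

Choose $\varpi=\varpi_0+o(\tau^{-\delta})$ in $C^6$, with $\varpi=\varpi_0$ for $x\ge-R-2$ and $\varpi^2=dA/d\omega$ on $\mathcal H$. Put $\psi=\varpi\phi$ and $\mathsf G=\varpi^{-2}\sqrt{|g|}\,g^{-1}$. The Lagrangian is $\mathsf G$ evaluated on $d\psi-\psi\,d\log\varpi$.

Integrate the cross term by parts. Do this everywhere for the Kerr part. For the difference from Kerr, first multiply by a cutoff equal to 1 on $x\le-R-1$ and to 0 on $x\ge-R$. The result has the form $\mathcal L_0+h(D\psi,D\psi)$.

Near $\mathcal H$, our normalisations show that $\check{\mathsf G}=\mathsf G-\mathsf G_0$ satisfies
$$\check{\mathsf G}^{\varrho\tau},\ \check{\mathsf G}^{\varrho\omega}=\varrho\cdot o(1),\qquad\check{\mathsf G}^{\varrho\varrho}=\varrho^2\cdot o(1)\qquad(\tau\to\infty).$$
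Its other components and the change in the potential are $o(1)$. All these $o(1)$ bounds hold in $C^1$. We also have
$$d\varrho/dx\approx w\approx\varrho,\qquad\partial_\varrho=-(dx/d\varrho)L+O(1)K .$$
So the $\flat\flat$ entries of $h$ are $o(1)$, and all other entries are $w^{1/2}o(1)$. The same holds after applying $T$, $\Phi$ or $\partial_x$. This is (h2) for large $\tau$. Conditions (h1), (h3) and (h4) follow from (H1) and (H2), with $\varepsilon$ replaced by $C\varepsilon$.

Now let $\tau_1$ be any sufficiently large time. Multiply $h$ by $\chi_0(\tau-\tau_1+1)$ for $x\le R$ and by $\chi_0(2t/\tau_1-1)$ for $x\ge2R$, interpolating in between. This defines a global operator $P$ as in Section 2, with constants independent of $\tau_1$. For $\tau\ge\tau_1$, the equation $P\psi=0$ is equivalent to $\Box_g\phi=0$. The function $\tau$ is a time function for $P$.

### 6.3. Conclusion

Take smooth compactly supported data on $\Sigma_{\tau_1}$ that vanish near $\mathcal H$. Bending $\Sigma_{\tau_1}$ to a level set of $t$ beyond their support, we see that they determine a global solution of $P\psi=0$. Uniformly in $\tau_1$,
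$$E(\tau_1-1)\approx\|\phi\|_{\tau_1}^2 . \tag{6.1}$$
Indeed, the energy estimate in Lemma 9 applies to $P$, with $\mathbf V=V$, between $\Sigma_{\tau_1}$ and $\Sigma_{\tau_1-1}$. There is no flux through $\mathcal H$. Between $\Sigma_{\tau_1-1}$ and $\{t=\tau_1-1\}$ we have $h=0$, and $V$ is Killing outside a compact set of fixed size. Gronwall's lemma gives (6.1).

By (5.5), $F_+=F_{\mathscr I}$. Since $\psi$ is smooth up to $\mathcal H$,
$$F_-=K\psi|_{\mathcal H}=\varpi F_{\mathcal H}\quad\text{for }\tau\ge\tau_1,$$
and $F_-=0$ before $\tau_1$. As $\varpi^2d\omega=dA$, Proposition 4(b) and (6.1) prove part 1 for these data.

General smooth compactly supported data are limits in $\mathcal E_{\tau_1}$ of such data, with a common $u_0$ on the far end. Their horizon fields converge on finite intervals by Lemma 9. On the far end, the inequality
$$\|\psi(t,x,\cdot)\|_{L^2(S^2)}^2\le(u+u_0)S,$$
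applied to differences, shows that the approximations converge uniformly on each strip of bounded $u$. So the limit defining $F_{\mathscr I}$ exists, and part 1 holds for all large $\tau_1$. In particular the radiation map
$$\mathcal E_{\tau_1}\to L^2(\mathcal H\cap\{\tau\ge\tau_1\})\oplus L^2(\mathbb R\times S^2) \tag{6.2}$$
is bounded and injective, with closed range.

To prove surjectivity, take $G_\pm$ as in Proposition 4(c), with $G_-$ supported in $u>\tau_1$. For large $n$, the data at $t=n$ are supported in $\tau>\tau_1$. The support of the solution therefore meets $\Sigma_{\tau_1}$ only where $t\le n$, which is away from $\mathcal H$. So its radiation fields lie in the range of (6.2).

A closed subspace is weakly closed, so the range contains $(\varpi^{-1}\partial_uG_-,\partial_uG_+)$. Derivatives of test functions are dense in $L^2$ of a line or of a half-line. Hence (6.2) is onto.

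Composing (6.2) with Lemma 9 proves part 2, and part 1 for the remaining $\tau_1$. ∎

## 7. Spacetimes that settle down to Minkowski space

**Proof of Theorem 2.** Evolution over a finite time is an isomorphism of $\dot H^1\times L^2$. So we may cut $H$ off to late times, as on the far end in Section 6.2. Put $\psi=r\phi$. There is one end, and
$$V=T,\qquad w=r^{-2},\qquad q=0,\qquad\mathcal A=Y .$$
Both (2.1) and (3.1) remain valid. Since $T$ is Killing for $g_0$, testing with $\theta T\psi$ gives $S\lesssim E(s)+\varepsilon X^2$.

Next test with $2\theta f\psi_r$, where $f=r/(1+r)$. In terms of $\phi$, this multiplier is $2\theta(f\partial_r+(1+r)^{-1})$, whose coefficients are Lipschitz on $\mathbb R^3$. The errors are $O(S+\varepsilon X^2)$, by (H1) for $r\le R+1$ and by (3.2) elsewhere. The bulk term is
$$f'(\dot\psi^2+\psi_r^2)+(2f/r-f')Y .$$
Since $f'$ decreases and $\psi|_{r=0}=0$, Hardy's inequality gives $\int f'r^{-2}\psi^2dr\le4\int f'\psi_r^2dr$. Therefore
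$$\int(1+r)^{-2}|D\psi|^2+(1+r)^{-1}Y\lesssim S+\varepsilon X^2 .$$
The third term of $e_*$ is estimated as in Lemma 5. Hence $X^2\lesssim E(s)$.

The local energy is now integrable in time, which gives (5.1). Sections 5.2–5.4 and the surjectivity argument of Section 6.3 apply unchanged to the single end. ∎

**Proof of Corollary 3.** We use the estimates of Lindblad [Li, §1.3]. In wave coordinates, $g=g_0+h^0+h^1$, where $h^0_{\alpha\beta}=\tilde\chi Mr^{-1}\delta_{\alpha\beta}$ and $\tilde\chi$ is a cutoff in $r/(1+t)$, equal to 1 beyond $1/2$. Replace $r$ by $r+M\tilde\chi\log r$. Let $Z$ now range over the Poincaré and scaling fields of the new coordinates. For $|I|\le2$ and some $\gamma'>0$, Lindblad proves
$$|Z^Ih^1|\lesssim\frac{\log(2+t+r)}{1+t+r},\qquad|Z^Ih^1_{LL}|\lesssim\frac{\langle u\rangle^{\gamma'}}{(1+t+r)^{1+\gamma'}} .$$
Where $\tilde\chi=1$, the new radius cancels the contribution of $h^0$ to $g^{-1}(du,du)$ up to quadratic terms. With $\delta'=\min(\gamma',1/4)$, it follows that
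$$|Z^IH|\lesssim(1+t+r)^{-3/4},\qquad|Z^I(H(du,du))|\lesssim\langle u\rangle(1+t+r)^{-1-\delta'},$$
the second bound for $r\ge t/2$. Both $\langle u\rangle\partial_t$ and $(t+r)L$ are bounded combinations of the fields $Z$. So (1.2) holds for $r\ge t/2$.

For $r\le t/2$ we have $|\partial^kH|\lesssim t^{-3/4-k}$ for $k\le2$. Make a change of coordinates, affine in the spatial variables, that parametrises the axis $r=0$ by proper time and makes the coordinate frame orthonormal along it. Cut it off to $r\le t/2$ and to large $t$. Its difference from the identity has $k$-th derivatives $O(t^{1/4-k})$ for $k\le2$.

The new $H$ still satisfies $|\partial H|\lesssim t^{-7/4}$, and it vanishes on the axis for large $t$. Thus $|H|\lesssim rt^{-7/4}$. The hypotheses of Theorem 2 now hold for every $\delta<\delta'$ and every $\varepsilon$. Apply the theorem in both time directions. ∎
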